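\documentclass[11pt]{article}

\usepackage{times,amsmath,amssymb}
\usepackage[a4paper]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newenvironment{proof}{\noindent {\bf Proof}.}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ai}{\mathrm{Ai}}

\begin{document}

\title{A functional limit theorem in equilibrium and heavy traffic for a large ring network
in which customers join the shorter of two neighboring queues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{small}
\noindent

\noindent
{\bf Abstract}.
Single server queues with service rate $\beta$ are placed on a ring of $N$ sites.
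Each pair of neighbors receives customers at rate $\alpha$, and these join the shorter of the two queues.
In equilibrium we let $N$ go to infinity, and then the load $\rho=\alpha/\beta$ go to $1$.
We prove that the queue lengths are of order $(1-\rho)^{-1/3}$.
With space scaled by $(1-\rho)^{-2/3}$ and time by $(1-\rho)^{-4/3}$, they converge
to the stationary solution of a stochastic heat equation with reflection.
The spatial profile is a Ferrari-Spohn diffusion, and the limit density of one queue is the square of an Airy function.
No mean-field equation and no formula for the invariant law are available.
The main tools are a multiscale comparison showing that discrepancies between coupled networks keep moving,
and a homogenization theorem for their motion.
\end{small}
\bigskip\hrule

\section{Introduction}

\subsection{The queuing network, and some notation}

The queues are indexed by the ring $\ZZ/N\ZZ$ with $N\ge3$, or by $\ZZ$.
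Each pair $\{x,x+1\}$ has its own Poisson stream of customers, of rate $\alpha$.
A customer joins the shorter of the two queues, and tosses a fair coin if they are equal.
Service times are exponential of rate $\beta$, and all these variables are independent.
We choose the unit of time so that $\alpha=1$, and set
\[
\beta=1+\eps\,,\qquad 0<\eps\le1\,,\qquad \rho=1/\beta\,,\qquad L=\eps^{-2/3}.
\]
The \emph{gradient} of a configuration $h=(h_x)$ is $\eta_x=h_{x+1}-h_x$.
Let $f(k)$ be $0$, $1/2$ or $1$ according as $k<0$, $k=0$ or $k>0$, and
\[
c_x(h)=f(\eta_x)+1-f(\eta_{x-1})\,.
\]
The length $Q_x$ of queue $x$ increases at rate $c_x(Q)$ and decreases at rate $\beta\One_{Q_x>0}$.

We ask what this local form of choice achieves in a large network under heavy load.
One consequence of our main result, Theorem~\ref{main}, is that in equilibrium on $\ZZ$
\begin{equation}\label{mean}
\EE(Q_0)\sim \frac{2\omega}{3}\,\bigl(2D(1-\rho)\bigr)^{-1/3}\qquad\mbox{as }\rho\uparrow1\,.
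\end{equation}
Here $-\omega=-2.338\ldots$ is the largest zero of the Airy function $\Ai$, and $D\in(0,1/2]$
is a diffusion constant which is characterized in Theorem~\ref{homog}.
We have no closed form for $D$.

\smallskip\noindent
{\em General notation\/}.
The letters $c$ and $C$ stand for positive constants whose values may change.
They never depend on $\beta\in[1,2]$, nor on the slopes $K$ of Section~\ref{traps}.
A quantity is \emph{negligible} in a parameter $T$ if it is $O(T^{-A})$ for every $A$, uniformly in the other parameters.
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.
We write $\Delta$ for the discrete Laplacian, $\theta_x$ for the shift, and $\Vert\cdot\Vert_p$ for the $L^p(\PP)$ norm.
Convergence in law of functions of $(t,x)$ refers to uniform convergence on compact sets, and the limits are continuous.

\subsection{Previous results: mean-field networks and local choice}

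When the two queues are sampled from the whole network, the fraction of queues of length at least $k$
converges in equilibrium to $\rho^{2^k-1}$, see Vvedenskaya et al.~\cite{VDK} and Mitzenmacher~\cite{Mitz}.
The mean length is then of order $\log(1/(1-\rho))$, against $\rho/(1-\rho)$ without choice.
Graham~\cite{Graham} proved the corresponding functional central limit theorem in equilibrium,
with a stationary Ornstein-Uhlenbeck limit.
Budhiraja, Mukherjee and Wu~\cite{BMW} showed that the mean-field dynamics persist
on suitably regular graphs whose degrees go to infinity.

For bounded degrees, neighboring queues remain dependent and the equations do not close.
The ring is the basic example. It was studied through simulations and approximations by Turner~\cite{Turner} and Gast~\cite{Gast}.
To our knowledge, not even the order of its queue lengths in heavy traffic was known for large $N$.

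Without services the model is the greedy graphical allocation process of Peres, Talwar and Wieder~\cite{PTW}.
Bansal and Feldheim~\cite{BF} record the conjecture that its fluctuations on a cycle are Brownian.
Okechukwu~\cite{Oke} obtained a lower bound of that order from the fact that influence spreads at most diffusively,
and our Lemma~\ref{local} is of the same nature.
We also need the converse fact, that influence does spread, and we need to treat empty queues.

The limit objects below are known for \emph{Gibbsian} interfaces above a wall.
Funaki and Olla~\cite{FO} derived the reflected equation of Nualart and Pardoux~\cite{NP} from reversible dynamics.
Ioffe, Shlosman and Velenik~\cite{ISV} derived the diffusion of Ferrari and Spohn~\cite{FS} from area-tilted random walks.
Those proofs start from an explicit invariant measure, which we lack.

\subsection{The outline of this paper}

If services also went on at empty queues, the lengths would drift by $-\eps t$ and fluctuate by $t^{1/4}$.
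These effects balance at time $L^2$, height $L^{1/2}$ and distance $L$.
Section~\ref{results} states the theorems which make this precise.

Section~\ref{coupl} describes the discrepancies between two coupled networks.
These are the second class particles of attractive systems, see Liggett~\cite{Liggett} and Bal\'azs~\cite{Balazs}.
They are martingales, but can move only where the gradient is close to $0$, and so might be trapped.
Section~\ref{traps} rules this out, by dominating the gradient with those of younger and younger tilted networks.
Section~\ref{tight} deduces tightness, in particular under the invariant laws.

Section~\ref{heat} derives the heat equation, using the environment seen from a discrepancy as in Kozlov~\cite{Kozlov}.
As for the balanced walks of Lawler~\cite{Lawler}, the point is to bound the density of this environment.
We do so by counting collisions.
Section~\ref{refl} restores the constraint $Q\ge0$ by a monotone splitting scheme in the spirit of
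Barles and Souganidis~\cite{BS}, and inverts the heavy traffic and long time limits.

\section{The functional limit theorem in equilibrium}
\label{results}

\subsection{Preliminaries}

\begin{thm}\label{equil}
For $\rho<1$ the network on $\ZZ$ has a unique invariant law which is also shift invariant.
It is the increasing limit of the laws of the network started empty.
It is also the limit as $N\to\infty$ of the invariant laws on the rings, for finite-dimensional marginals.
\end{thm}

\begin{proof}
On a ring, the generator applied to $\sum Q_x^2$ is at most $3N-2\eps\sum Q_x$.
Hence the ring is ergodic and $\EE(Q_0)\le3/(2\eps)$ in equilibrium.
The limit points as $N\to\infty$ are shift invariant.
They are invariant for the network on $\ZZ$, since the rates are bounded and local.

Let $Q'$ be any stationary and shift invariant network.
By the coupling of Section~\ref{graph}, the network started empty increases in law to such a network $Q$, and we may take $Q\le Q'$.
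For both, upward and downward jumps at $0$ have equal rates and $\EE(c_0)=1$, so that
$\PP(Q_0=0)=\PP(Q'_0=0)=1-\rho$.
If $Q_0(0)<Q'_0(0)$ had positive probability, then a succession of services would give $Q_0(1)=0<Q'_0(1)$
with positive probability, which is impossible.
\end{proof}

From now on we work on $\ZZ$, and ``in equilibrium'' refers to this law.

\subsection{The free network and the diffusion constant}

In the \emph{free network} $h$, every coordinate decreases at rate $\beta$ whatever its value, and may become negative.
Here we allow $\beta=1$. The gradient $\eta$ is then itself a Markov process.
The free network started from $h=0$ is called \emph{flat}.

Couple two free networks as in Section~\ref{coupl}, and let their gradients differ initially by $\pm1$ at a single site.
This remains so at all times. The position $X_t$ of this \emph{lone discrepancy} jumps to each side at rate
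$a_t=|f(\eta_{X_t}(t)\pm1)-f(\eta_{X_t}(t))|$.

\begin{thm}\label{homog}
Let $\beta=1$. The gradient of the flat network converges in law for large times to an invariant law $\mu$.
There is a constant $D\in(0,1/2]$ such that, if $\eta(0)$ has law $\mu$,
then $t^{-1}\int_0^t a_s\,ds\to D$ a.s.\ for a lone discrepancy of either sign.
\end{thm}

Let $B$ be a Brownian motion with $\EE(B_t^2)=2Dt$, let $(P_t)$ be its semigroup,
and let $\xi$ be an independent space-time white noise.

\begin{thm}\label{free}
Let $h$ be flat. As $\eps\to0$, the process $z^\eps(t,x)=L^{-1/2}h_{\lfloor Lx\rfloor}(L^2t)+t$
converges in law to the mild solution $z$ of $\partial_tz=D\partial_x^2z+\sqrt2\,\xi$ with $z(0,\cdot)=0$.
\end{thm}

\subsection{The reflected stochastic heat equation}

The limit equation for the queues is
\begin{equation}\label{spde}
\partial_tu=D\partial_x^2u-1+\sqrt2\,\xi+\Lambda\,,\qquad u\ge0\,,\qquad \Lambda\ge0\,,\qquad \int u\,d\Lambda=0\,,
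\end{equation}
where the measure $\Lambda$ accounts for idleness.
We construct its stationary solution by an analog of the Loynes formula.
Let $z^T$ solve the equation of Theorem~\ref{free} starting from $0$ at time $-T$. For $t\ge-T$ let
\begin{equation}\label{loynes}
u^T(t,x)=\sup_{\tau\le t+T}\EE_B\left(z^T(t,x)-z^T(t-\tau,x+B_\tau)-\tau\right),
\end{equation}
where $\tau$ runs over the stopping times of $B$ and the expectation is over $B$ only.
For $T'>T$ the function $z^{T'}-z^T$ solves the heat equation after time $-T$.
Hence the payoff of a given $\tau$ does not depend on $T$, and $u^T$ increases with $T$. We set $u=\lim_{T\to\infty}u^T$.

\begin{thm}\label{airy}
The field $u$ is finite, has a continuous version, and is stationary in $t$ and $x$.
It is the increasing limit, as $T$ and $R$ go to infinity, of the solutions of (\ref{spde})
on $(-T,\infty)\times(-R,R)$ with zero initial and boundary values.
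Let $\Phi(y)=\Ai\bigl((2D)^{1/3}y-\omega\bigr)$.
For each $t$, the process $(u(t,x))_{x\in\RR}$ is the stationary diffusion on $(0,\infty)$ with generator
\[
\frac1{2D}\frac{d^2}{dy^2}+\frac1D\,\frac{\Phi'(y)}{\Phi(y)}\frac d{dy}\,,
\]
and $u(t,x)$ has a density proportional to $\Phi(y)^2$ on $(0,\infty)$.
\end{thm}

\subsection{Tightness of the invariant laws}

\begin{lem}\label{inv}
For every $p$ there is $C_p$ such that in equilibrium, for all $\eps\in(0,1]$ and $b\ge1$,
\[
\PP\left(\exists x\in\ZZ:\ L^{-1/2}Q_x>b+\frac{|x|}{bL}\right)\le C_p\,b^{-p}.
\]
\end{lem}

\subsection{The main result: the functional limit theorem in equilibrium}

\begin{thm}\label{main}
Let the network be in equilibrium. As $\eps\to0$, the process
\[
u^\eps(t,x)=\eps^{1/3}\,Q_{\lfloor \eps^{-2/3}x\rfloor}\bigl(\eps^{-4/3}t\bigr)\,,\qquad (t,x)\in\RR^2,
\]
converges in law to the stationary solution $u$ of (\ref{spde}).
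In particular $(1-\rho)^{1/3}Q_0$ converges in law, with all its moments,
to the law with density proportional to $\Ai\bigl((2D)^{1/3}y-\omega\bigr)^2$ on $(0,\infty)$, and (\ref{mean}) holds.
\end{thm}

By Theorem~\ref{equil}, this describes the rings when $N\to\infty$ first and $\rho\uparrow1$ next.
We do not treat simultaneous limits.

\section{Couplings and martingales}
\label{coupl}

\subsection{The graphical construction}
\label{graph}

For $x\in\ZZ$ let $\mathcal L_x$ and $\mathcal R_x$ be Poisson processes on $\RR\times[0,1]$ with Lebesgue intensity,
and $\mathcal D_x$ a Poisson process of rate $\beta$ on $\RR$, all independent. Their points are called \emph{rings}.
\begin{itemize}
\item A ring of $\mathcal L_x$ with mark $\upsilon$ adds a customer at $x$ if $\upsilon\le f(\eta_x)$.
\item A ring of $\mathcal R_x$ with mark $\upsilon$ adds a customer at $x+1$ if $\upsilon>f(\eta_x)$.
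\item A ring of $\mathcal D_x$ removes a customer at $x$. In the true network it does so only if $Q_x>0$.
\end{itemize}
This gives the required jump rates.
Over a bounded time, the state of a site depends only on data within a random distance which has exponential tails.
Unless stated otherwise all networks use the same rings.
The filtration $(\FF_t)$ may contain extra randomness, independent of the future rings.

If $h\le h'$ and $h_x=h'_x$, then a ring which increases $h_x$ also increases $h'_x$.
Hence order is preserved between two free networks, and between two true networks.
A true network stays above the free network with the same initial state,
and a free network which stays positive everywhere is a true network.
The construction is symmetric under the reflection of $\ZZ$, which changes the sign of the gradient.

\subsection{Discrepancies}

A \emph{walker} is an adapted process $X$ on $\ZZ$ with jumps $\pm1$, whose left and right jump intensities are equal
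to some $a_t\le1/2$. Its \emph{clock} is $\Gamma_t=\int_0^t2a_s\,ds$.
Both $X$ and $X^2-\Gamma$ are martingales, and the exponential martingale gives
\begin{equation}\label{displ}
\PP\Bigl(\sup_{s\le t}|X_s-X_0|\ge r\Bigm|\FF_0\Bigr)\le Ce^{-r/\sqrt t},\qquad t\ge1\,.
\end{equation}
If $Z$ is the difference of two walkers, then convexity of $|\cdot|$ gives
\begin{equation}\label{tanaka}
\EE(\mbox{number of jumps of $Z$ from $0$ during $[0,t]$})\le\EE(|Z_t|-|Z_0|)\le2\sqrt t\,.
\end{equation}

For two free networks let $w=h'-h$, $\zeta=\eta'-\eta$, and $g_x=f(\eta'_x)-f(\eta_x)$.
We place at $x$ a number $|\zeta_x|$ of \emph{discrepancies}, of the sign of $\zeta_x$.
The only rings which modify $w$ are those of $\mathcal L_x$ and $\mathcal R_x$ with marks between $f(\eta_x)$ and $f(\eta'_x)$.
The former move one discrepancy from $x$ to $x-1$, and the latter move one from $x$ to $x+1$.
We choose the moving discrepancy uniformly among those at $x$.
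If it lands among discrepancies of the opposite sign, then it annihilates with one of them, chosen uniformly.
Both are then frozen and are no longer \emph{alive}.

No discrepancy is ever created, so the order $\eta\le\eta'$ is preserved.
Each discrepancy is a walker, with intensity $|g_x|/|\zeta_x|\le1/2$ when it is alive at $x$.
While alone at its site, it moves as a lone discrepancy.
The value $w_x$ changes only when a discrepancy jumps between $x-1$ and $x$.

\begin{lem}\label{local}
Let $\Psi:\NN\to\NN$ be non-decreasing and vanish on $\{0,\dots,r\}$.
If $w_x(0)\le k+\Psi(|x|)$ for all $x$ and some integer $k$, then for $t\ge1$
\[
\EE\Bigl(\sup_{s\le t,\,|x|\le r}(w_x(s)-k)^+\Bigm|\FF_0\Bigr)\le Ct^{-1/2}\sum_{j>r}\Psi(j)\,e^{-(j-r)/\sqrt t}.
\]
\end{lem}

\begin{proof}
By monotonicity we may assume equality at time $0$.
The supremum is then at most the number of discrepancies which enter the window.
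Use (\ref{displ}) and sum by parts.
\end{proof}

\begin{lem}\label{release}
Assume that $x$ holds $m\ge1$ discrepancies and that $|\eta_x|\le M$.
With conditional probability at least $c_M/m$, a given one of them leaves $x$ within one unit of time,
before any other enters or leaves.
\end{lem}

\begin{proof}
Use rings of $\mathcal L_x$ with marks below $1/2$ while $\eta_x>0$, or rings of $\mathcal R_x$ with marks above $1/2$ while $\eta_x<0$.
Once $\eta_x=0$, use a ring of $\mathcal L_x$ with mark above $1/2$ if $\zeta_x>0$, or of $\mathcal R_x$ with mark below $1/2$ if $\zeta_x<0$.
Forbid all other rings near $x$. This has probability at least $c_M$, and a discrepancy leaves at the last ring at the latest.
\end{proof}

For later use, note that for $m=1$ the discrepancy moves only at the last of these rings, which does not affect $h$.

\subsection{The influence of one customer}

Define the \emph{flux} $Y_x(t)=\int_0^tf(\eta_x(s))\,ds$. For a free network
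\begin{equation}\label{dynkin}
h_x(t)=h_x(0)-\eps t+Y_x(t)-Y_{x-1}(t)+M_x(t)\,,
\end{equation}
where the $M_x$ are orthogonal martingales with jumps $\pm1$ and brackets $\int_0^t(c_x+\beta)\,ds$.

Adding or removing one customer at $x$ creates two discrepancies $X<X'$ of opposite signs, at $x-1$ and $x$.
They move as lone discrepancies until the time $\tau$ when they meet.
Until then $|w|$ is the indicator of $(X,X']$, and afterwards $w=0$.

\begin{lem}\label{dipole}
Let $\Gamma$ be the sum of the two clocks. For any initial state and $r,t\ge1$:

\noindent(a) The probability that $X$ or $X'$ moves a distance $r$ before $\tau$ is at most $C/r$.

\noindent(b) We have $\PP(\Gamma_\tau\ge t)\le Ct^{-1/2}$ and $\EE(\Gamma_{\tau\wedge t})\le Ct^{1/2}$.

\noindent(c) For $s\le t$, the customer changes $\EE(Y_0(s))$ by at most $\min\bigl(1,C\sqrt t\,e^{-|x|/\sqrt t}\bigr)$.
A lone discrepancy at $x$ changes it by at most $C\sqrt t\,e^{-|x|/\sqrt t}$.
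\end{lem}

\begin{proof}
Stop the martingale $X'-X$ when it hits $0$ or an integer $r$.
It hits $r$ with probability $1/r$, and the expected clock at that time is $r-1$.
This gives (a) by the Doob inequality, and (b) by taking $r=\lceil\sqrt t\,\rceil$.

A discrepancy changes $\EE(Y_0(s))$ by $\pm\EE\int_0^sa_v\One_{X_v=0}\,dv=\pm\frac12\EE(|X_s|-|X_0|)$.
This is at most $C\sqrt t\,e^{-|x|/\sqrt t}$ in absolute value, by (\ref{displ}).
The sum of the two opposite contributions is bounded by $\frac12(\EE|X'_s-X_s|+1)=1$.
\end{proof}

Let $F$ be a square integrable functional of a free network.
We call \emph{influences} the changes $\delta_x^\pm F(s)$ in $\EE(F\mid\FF_s)$ caused by adding or removing a customer at $x$ at time $s$.
By the martingale representation for Poisson processes~\cite{LP}, these are the jumps of the martingale $\EE(F\mid\FF_s)$,
and its Doob-Meyer bracket satisfies
\begin{equation}\label{bracket}
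d\langle\EE(F\mid\FF_\cdot)\rangle_s\le2\sum_x\left(\delta_x^+F(s)^2+\delta_x^-F(s)^2\right)ds\,.
\end{equation}
We shall combine this with the Bernstein and Burkholder-Rosenthal inequalities.

\section{Discrepancies are not trapped}
\label{traps}

\subsection{Tilted networks}

A \emph{run of slope} $K\ge0$ is a free network started from $h_x=\lfloor Kx\rfloor$.
For an integer $r\ge1$ let
\[
G(x,y)=\frac{(r+x\wedge y)(r-x\vee y)}{2r}\,\One_{|x|,|y|\le r}\,,\qquad p_\pm(x)=\frac{r\pm x}{2r}\,.
\]
Then $\sum_yG(x,y)=(r^2-x^2)/2$ for $|x|\le r$, and for $|x|<r$
\begin{equation}\label{green}
\Delta_xG(x,y)=-\One_{y=x}\,,\qquad
\Delta_yG(x,y)=-\One_{y=x}+p_+(x)\One_{y=r}+p_-(x)\One_{y=-r}\,.
\end{equation}

\begin{lem}\label{runs}
There is a continuous function $\sigma$ such that $\sigma(0)=1/2$, $\sigma(K)\to1$ as $K\to\infty$ uniformly in $\beta$,
and $|\EE(Y_y(t))-\sigma(K)t|\le Ct^{0.8}$ for a run of slope $K$.
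For each site $y$ and $r\le T^{0.51}$, w.o.p.\ for all $t\le T$ and $|x|\le r$
\begin{equation}\label{regular}
|Y_y(t)-\sigma(K)t|\le CT^{0.8},\qquad
\Bigl|\sum_jG(x,j)\bigl(\eta_{y+j}(t)-K\bigr)\Bigr|\le CT^{0.8}.
\end{equation}
\end{lem}

\begin{proof}
{\em Concentration\/}. Let $m_K(t)=\EE(Y_0(t))$.
By Lemma~\ref{dipole}~(c), for $t\le T$ the influences on $Y_y(t)$ are bounded by $1$,
and their absolute values have sum $O(T^{1/2}\log T)$.
A shift of the initial state changes it by a constant and at most one customer per site.
Hence $\EE(Y_y(t))=m_K(t)+O(T^{1/2}\log T)$.
By (\ref{bracket}) and the Bernstein inequality at integer times, the first bound in (\ref{regular}) holds w.o.p.\
with $m_K(t)$ in place of $\sigma(K)t$.

By (\ref{dynkin}), $\eta_y(t)-K=(\eta_y(0)-K)+\Delta Y_y(t)+(M_{y+1}(t)-M_y(t))$.
We sum against $G$ and sum by parts, noting that the increments of $G$ are bounded by $1$.
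The first term gives $O(r)$.
The second gives $-Y_{y+x}+\sum_\pm p_\pm(x)Y_{y\pm r}$, in which $m_K$ cancels.
The third gives a martingale with bracket $O(rT)$.
This proves the second bound in (\ref{regular}).

{\em Additivity\/}.
We first show that if $\eta'(0)-\eta(0)=\Delta W$ for a bounded integer sequence $W$, then
\begin{equation}\label{maxp}
|\EE(Y'_0(s))-\EE(Y_0(s))|\le2\sup|W|\,.
\end{equation}
For this purpose only, couple the networks by giving them the same arrivals on each pair, the same coins, and the same services.
Let $A_x$ count the customers of the pair $\{x,x+1\}$ who join $x$, so that $\EE(A_x)=\EE(Y_x)$.
With $W(s)=W+A'(s)-A(s)$ we have $\eta'(s)-\eta(s)=\Delta W(s)$.
The value $W_x$ can increase, by $1$, only when $\Delta W_x>0$, and can decrease only when $\Delta W_x<0$.
Hence $\sup|W(s)|$ does not increase, and (\ref{maxp}) follows.

Now let $T=t+s$ be large and $r=\lfloor T^{0.51}\rfloor$.
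Take the integer solution of $\Delta W=\eta(t)-\eta(0)$ on $(-r,r)$ with $W_{-r}=0$ and $0\le W_r<2r$, extended by $0$.
By the second bound in (\ref{regular}), $|W|\le CT^{0.8}$ w.o.p.
The gradients $\eta(t)$ and $\eta(0)+\Delta W$ then differ only at sites $|y|\ge r$, by $O(T)$ in mean.
By Lemma~\ref{dipole}~(c) this has a negligible effect on the mean flux at $0$ during a time $s$.
The Markov property and (\ref{maxp}) give
\[
|m_K(t+s)-m_K(t)-m_K(s)|\le C(t+s)^{0.8},
\]
which is trivial for bounded $t+s$.
Hence $2^{-k}m_K(2^kt)$ converges to a limit within $Ct^{0.8}$ of $m_K(t)$.
This limit is additive and lies in $[0,t]$, so it has the form $\sigma(K)t$.

Symmetry gives $\sigma(0)=1/2$. For fixed $t$ we have $m_K(t)\to t$ as $K\to\infty$, and hence $\sigma(K)\to1$.
Lemma~\ref{dipole}~(c) gives $\limsup_{K'\to K}|m_{K'}(t)-m_K(t)|=O(t^{1/2}\log t)$, and hence $\sigma$ is continuous.
\end{proof}

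For $T$ so large that $T^{-0.01}\le1/4$, let $K(T)$ be the least $K\ge0$ such that
\[
\sigma(K)=1/2+T^{-0.01}.
\]
It is non-increasing in $T$, and bounded by a constant $K_0$.

\subsection{A comparison result}

The next lemma says that a run with a larger flux soon has a larger gradient \emph{at every site}.

\begin{lem}\label{annih}
Let $\eta$ be the gradient of a run started at time $0$, and $\eta'$ that of the run of slope $K'=K(T')$ started at a time $s\in[0,T-T']$.
Assume either that the first run has slope $K=K(T)$ and $T'=T^{0.9}$, or that it has slope $K=0$ and $T^{0.9}\le T'\le T$.
Then for each $x$, w.o.p.
\[
\eta_x(t)\le\eta'_x(t)\,,\qquad s+(T')^{0.95}\le t\le s+T'.
\]
\end{lem}

\begin{proof}
In this proof $\zeta=\eta-\eta'$ and $g=f(\eta)-f(\eta')$, and we must eliminate the positive discrepancies.
For large $T$ we have $K'\ge K$ and $d:=\sigma(K')-\sigma(K)\ge\frac12(T')^{-0.01}$.
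Let $S=(T')^{0.9}$ and $r=\lceil2\sqrt S\,\rceil$.
Let $\vartheta$ be the first time after $s$ at which (\ref{regular}) fails for one of the runs and some $y$ within distance $3T$ of $x$.
Then $\vartheta>s+T'$ w.o.p.
If $\vartheta>s$, the bounds hold at time $\vartheta$ too with a larger constant, since a ring changes the sums by at most $1$.

Consider a positive discrepancy $X$ which is alive at a time $t_0<\vartheta$, within distance $2T$ of $x$.
Shift space so that $X_{t_0}=0$, and set
\[
Z_t=\sum_yG(X_t,y)\zeta_y(t)-\sum_\pm p_\pm(X_t)\int_{t_0}^tg_{\pm r}(v)\,dv\,.
\]
We claim that $Z$ is a supermartingale as long as $X$ is alive and $|X|<r$.
Let $a$ be the intensity of $X$. The first sum is $G(X,X)+\sum_yG(X,y)(\zeta_y-\One_{y=X})$.
By (\ref{green}), the jumps of $X$ give it the drift $a(-1/r-(\zeta_X-1))\le0$.
The jumps of the other discrepancies give it the drift
\[
\sum_y(g_y-a\One_{y=X})\Delta_yG(X,y)=-(g_X-a)+\sum_\pm p_\pm(X)g_{\pm r}\,,
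\]
where $g_X\ge a$.
As $p_\pm(X)$ are martingales, the second sum in $Z$ compensates the last term. This proves the claim.

On the other hand, up to time $\vartheta$ the bounds (\ref{regular}) give
\[
Z_t-Z_{t_0}\ge\tfrac12(K'-K)X_t^2+d\,(t-t_0)-CT^{0.8}\ge d\,(t-t_0)-CT^{0.8}.
\]
Stop at $\vartheta$, at annihilation, when $|X|=r$, or at $t_0+S$, whichever comes first.
The expected duration is at most $CT^{0.8}/d\le C(T')^{0.899}\le S/4$.
The probability that $|X|$ reaches $r$ within time $S$ is at most $S/r^2\le1/4$.
Hence the conditional probability that $X$ is alive at $t_0+S<\vartheta$ is at most $1/2$.

We repeat this $\lfloor(T')^{0.05}\rfloor$ times.
At time $s$ each site holds $O(T)$ discrepancies in mean.
By (\ref{displ}), w.o.p.\ those starting farther than $T$ from $x$ do not reach $x$ by time $s+T'$,
and the others stay within distance $2T$. A union bound concludes.
\end{proof}

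\subsection{The gradient along a walker}

Let $q_M(T)$ be the supremum of
$T^{-1}\EE\int_0^T\One\{\eta_{X_t}(t)>M\}\,dt$ over $\beta$, filtrations and walkers $X$,
where $\eta$ is the gradient of the run of slope $K(T)$. The starting point of $X$ is arbitrary.

\begin{lem}\label{trap}
We have $\lim_{M\to\infty}\sup_Tq_M(T)=0$.
\end{lem}

\begin{proof}
Condition on $X_0$. The walker stays within distance $T$ of it w.o.p.
Cut $[0,T]$ into intervals of length $T'=T^{0.9}$ and a remainder, and start a run of slope $K(T')$ at the beginning of each interval.
Lemma~\ref{annih} and a union bound give, uniformly in $M$,
\[
q_M(T)\le q_M(T')+(T')^{-0.05}+T'/T+\mbox{negligible}\le q_M(T^{0.9})+CT^{-0.04}.
\]
By iteration, $\sup_Tq_M(T)\le\sup_{T\le T_0}q_M(T)+CT_0^{-0.04}$ for large $T_0$.
For $T\le T_0$, the gradient at the walker is at most $K_0+1$ plus the number of rings before $T_0$ near the range of the walker.
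This bound is tight, uniformly over walkers. Let $M\to\infty$ and then $T_0\to\infty$.
\end{proof}

\begin{lem}\label{mobile}
Let $\eta$ be the gradient of the flat network. The following hold uniformly in $s\ge0$.

\noindent(a) Let $\eta^\pm$ be the gradients of the free networks started at time $s$ from $\lfloor\pm K(S)x\rfloor$.
For each $x$, with probability overwhelming in $S$, we have $\eta^-_x\le\eta_x\le\eta^+_x$ during $[s+S^{0.95},s+S]$.

\noindent(b) For $\delta>0$ there is $M$ such that, for all large $S$ and every walker with deterministic $X_s$,
we have $\EE\int_s^{s+S}\One\{|\eta_{X_t}(t)|>M\}\,dt\le\delta S$.

\noindent(c) Start a lone discrepancy at a given site at time $s$.
With probability overwhelming in $T$, its clock increases by at least $cS$ on every subinterval of $[s,s+T]$ of length $S\ge T^{1/4}$.
\end{lem}

\begin{proof}
Let $S_0=S$ and $S_{j+1}=S_j^{10/9}$, and let $J$ be the last index such that $S_J\le s+S$.
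For $j\le J$ start a run of slope $K(S_j)$ at time $s+S-S_j$, with gradient $\eta^j$.
Lemma~\ref{annih} gives $\eta_x\le\eta^J_x\le\cdots\le\eta^0_x=\eta^+_x$ during $[s+S^{0.95},s+S]$.
The probabilities of failure are $O(S_j^{-A})$, and their sum is negligible in $S$.
The lower bound follows by reflection.
Then (b) follows from (a), (\ref{displ}) and Lemma~\ref{trap}.

For (c), cut time into blocks of length $T^{1/8}$.
By (a) and the Markov inequality, w.o.p.\ the following is true at the beginning of every block:
the discrepancy is within distance $T$ of its starting point, and the conditional probability that (a) fails for this block
at a site within distance $2T$ is at most $1/T$.
By Lemma~\ref{trap}, the conditional expected time spent on $\{|\eta_X|\le M\}$ is then at least half the block, for a suitable fixed $M$.
By Lemma~\ref{release}, the conditional expected increment of the clock is at least $cT^{1/8}$.
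This increment is at most $T^{1/8}$, and we apply the Azuma inequality to sequences of at least $T^{1/8}/2$ consecutive blocks.
\end{proof}

\subsection{The stationary gradient}

\begin{lem}\label{stat}
The gradient at time $0$ of the flat network started at time $-s$ converges in probability at each site as $s\to\infty$, uniformly in $\beta$.
The limit has an invariant law $\mu_\beta$, which is ergodic under shifts and symmetric under reflection.
The gradient of the flat network at time $t$ converges in law to $\mu=\mu_1$ as $t\to\infty$ and $\beta\to1$.
Lemma~\ref{mobile} also holds for the stationary gradient.
\end{lem}

\begin{proof}
Start the flat network and the run of slope $K(S)$ together. Their discrepancies are all positive and have density $K(S)$.
By Lemmas~\ref{trap} and~\ref{mobile}~(b), each of them spends in mean at least half of $[0,S]$ at sites where both gradients lie in $[-M,M]$.
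By Lemma~\ref{release} it makes at least $cS$ jumps in mean.
Discrepancies leave $x$ at total rate $2g_x$, so averaging over $x$ and using Lemma~\ref{runs} yields
\[
cK(S)S\le(\sigma(K(S))-\sigma(0))S+CS^{0.8}.
\]
Thus $K(S)\le CS^{-0.01}$.

Consider two flat networks started before time $-S$.
At time $0$, w.o.p.\ at a given site, their gradients lie between $\eta^-$ and $\eta^+$ started at time $-S$.
We have $\eta^-\le\eta^+$, and the spatial average of $\EE(\eta^+_x-\eta^-_x)$ is $2K(S)$.
By shift invariance, the two gradients differ at a given site with probability $O(S^{-0.01})$.
This proves the convergence. The limit is a shift covariant function of the rings, hence is ergodic.
The other statements follow by passing to the limit on bounded regions of space-time, where the dynamics are continuous in $\beta$.
\end{proof}

\section{Tightness estimates}
\label{tight}

\subsection{Finite horizon bounds for the free network}

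\begin{lem}\label{anti}
Let the clock of a walker increase by at least $cS$ on every interval of length $S\ge k^2\ge1$.
There are $\gamma\in(0,1)$ and $C$, depending only on $c$, such that
$\PP(|X_t|\le k\mid\FF_0)\le C(k/\sqrt t)^\gamma$ for $t\ge k^2$.
\end{lem}

\begin{proof}
Let $A\ge2$, $S_j=k^2A^{2j}$, and $y_j=X_{t-S_j}/\sqrt{S_j}$ for $S_j\le t$.
Then $y_{j-1}=A(y_j+\chi)$, where given the past $\chi$ is centered, has variance in $[c/2,1]$, and has a bounded fourth moment.
By the Paley-Zygmund inequality, $|y_j+\chi|\ge c_1$ with conditional probability at least $c_1$, for some $c_1>0$ independent of $A$.

Let $\psi(y)=\min(1,4/|y|)$.
If $|y_j|\le4$, the conditional mean of $\psi(y_{j-1})$ is at most $1-c_1+4/(Ac_1)$.
Otherwise, by the Chebyshev inequality it is at most $8/(A|y_j|)+4/y_j^2\le(2/A+1/4)\psi(y_j)$.
For large $A$ it is thus at most $\lambda\psi(y_j)$ in both cases, with $\lambda<1$.
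Finally $\PP(|X_t|\le k\mid\FF_{t-k^2})\le\psi(y_0)$, and we iterate.
\end{proof}

\begin{lem}\label{holder}
Let $h$ be flat and $\hat h_x(t)=h_x(t)+\eps t$.
There is $\gamma'>0$ such that for all $p$, $T\ge1$, $t,t'\le T$ and $|x-y|\le\sqrt T$,
\[
\Vert\hat h_x(t)-\hat h_y(t')\Vert_p\le C_pT^{1/4}\left(\frac{1+|x-y|+|t-t'|^{1/2}}{\sqrt T}\right)^{\gamma'}.
\]
Moreover $\bigl\Vert\sup_{t\le T,\,|x|\le\sqrt T}|\hat h_x(t)|\,\bigr\Vert_p\le C_pT^{1/4}$,
and the processes $z^\eps$ are tight with continuous limit points.
\end{lem}

\begin{proof}
We may assume that $T$ is large. Shift invariance gives $\EE(\hat h_x(t))=0$.

{\em Space increments\/}. Let $F=h_x(t)-h_y(t)$ and $k=\max(|x-y|,T^{1/4})$.
Consider a customer added or removed at site $j$ at time $t-s$.
Its influence is at most the conditional probability that, after a time $s$, its two discrepancies are alive and one of them lies between $x$ and $y$.
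By Lemma~\ref{mobile}~(c), their clocks satisfy the lower bounds stated there, outside an event
whose conditional probability $e_j$ is negligible in every $L^p$.
If these bounds cease to hold, we replace the discrepancy from then on by a walker of intensity $1/2$, to which Lemma~\ref{anti} applies.
We use Lemma~\ref{dipole}~(b) on the first half of the time $s$, and Lemma~\ref{anti} on the second half.
The influence is thus at most $\varrho(s)+Ce_j$, where
\[
\varrho(s)=1\quad\mbox{for }s\le2T^{1/4},\qquad
\varrho(s)=Cs^{-1/2}\min(1,k/\sqrt s)^\gamma\quad\mbox{otherwise}.
\]
By Lemma~\ref{dipole}~(a) it is also at most $C/(1+d_j)$, where $d_j$ is the distance from $j$ to $\{x,y\}$.
The sum over $j$ of the squared influences is therefore at most $C\varrho(s)+C\sum_je_j^{1/2}(1+d_j)^{-3/2}$.
The last sum is negligible in $L^p$, and $\int_0^T\varrho(s)\,ds\le C\sqrt T(k/\sqrt T)^\gamma$.
Now (\ref{bracket}) and the Burkholder-Rosenthal inequality give the bound for $t=t'$, with $\gamma'=\gamma/4$.

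{\em Time increments\/}. Let $t<t'$ and $S=\max(t'-t,1)$.
The same argument, without Lemma~\ref{anti}, gives
\[
\Vert\hat h_x(t')-\EE(\hat h_x(t')\mid\FF_t)\Vert_p\le C_p(T^{1/8}+S^{1/4})\,.
\]
Let $\Psi(j)=\max_{|y-x|\le j}|h_y(t)-h_x(t)|$.
Dyadic chaining gives $\Vert\Psi(j)\Vert_p\le C_pT^{1/4}(j/\sqrt T)^{\gamma'}$ for $j\le\sqrt T$,
and the triangle inequality gives $\Vert\Psi(j)\Vert_p\le C_pT^{1/4}j/\sqrt T$ for larger $j$.
Compare $h$ with the free network started at time $t$ from the constant $h_x(t)$.
Lemma~\ref{local} with $r=0$, used in both directions, yields
\[
\Vert\EE(\hat h_x(t')\mid\FF_t)-\hat h_x(t)\Vert_p\le C_pT^{1/4}(S/T)^{\gamma'/2}.
\]
This proves the first statement.
The others follow by Kolmogorov chaining over integer times.
Indeed, the largest number of rings near a site in a unit of time is $O(\log T)$ in $L^p$ over the region considered.
\end{proof}

\begin{lem}\label{cone}
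Let $\varphi(x)=b+\kappa|x|$ and $t_*>0$. Assume that $\ell:=b/(\kappa\sqrt{t_*})\ge1$, $t_*L^2\ge1$, and $b\sqrt L\ge1000$.
Outside an event of probability at most $C_p\,\ell\,(t_*^{1/4}/b)^p+Ce^{-c\ell}$, for any $p\ge2$,
the free network $h'$ started from $\lfloor\sq{L}\,\varphi(x/L)\rfloor$ satisfies
\[
\left|L^{-1/2}h'_x(L^2t)+t-\varphi(x/L)\right|\le\varphi(x/L)/12\,,\qquad x\in\ZZ\,,\ t\le t_*\,.
\]
\end{lem}

\begin{proof}
Write $h'=h+w$ with $h$ flat, and use the scaled variables.
Cover $\RR$ by intervals of length $\sqrt{t_*}$.
By Lemma~\ref{holder}, the bound $|z^\eps|\le\varphi/30$ fails with probability at most
\[
C_p\sum_{j\ge0}\left(\frac{t_*^{1/4}}{b+\kappa j\sqrt{t_*}}\right)^p\le C_p\,\ell\,(t_*^{1/4}/b)^p.
\]
For $w$, consider the window of center $x_0$ and radius $r=\varphi(x_0)/(200\kappa)$.
Within distance $2r$ of $x_0$, the function $\varphi$ differs from $\varphi(x_0)$ by at most $\varphi(x_0)/100$.
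By Lemma~\ref{local} and the Markov inequality, $|L^{-1/2}w-\varphi(x_0)|\le\varphi(x_0)/40$ in this window up to time $t_*$,
outside probability $Ce^{-cr/\sqrt{t_*}}$.
We cover $\RR$ by such windows, whose radii grow geometrically from $\ell\sqrt{t_*}/200$, and sum.
\end{proof}

\subsection{Bounds on the invariant laws: proof of Lemma~\ref{inv}}

We may assume that $b$ is large. Let $b_j=(3/2)^jb$ and $\varphi_j(x)=b_j+|x|/b_j$.
Apply Lemma~\ref{cone} to $\varphi_j$ with $t_*=b_j/2$.
Outside probability $C_pb_j^{-p}$, for any $p$, the free network stays positive, and its scaled state at time $t_*$ is at most
\[
\tfrac{13}{12}\varphi_j-\tfrac12b_j\le\varphi_{j-1}\,.
\]
On this event, a true network which lies below $\varphi_j$ lies below $\varphi_{j-1}$ after the scaled time $b_j/2$.
Start the network empty at the scaled time $-(b_1+\cdots+b_J)/2$, and apply this for $j=J,\dots,1$.
At time $0$ it lies below $\varphi_0$, outside probability $C_pb^{-p}$.
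Let $J\to\infty$ and use Theorem~\ref{equil}.

\section{The derivation of the heat equation}
\label{heat}

\subsection{The environment seen from a discrepancy}

\begin{lem}\label{krylov}
Let $\eta$ be the flat or the stationary gradient.
Let $\eta'$ start at time $s$ from $\eta(s)+\zeta^0$, where $\zeta^0$ is deterministic and has $n$ discrepancies, and let $X$ be one of these.
Let $\pi$ be the average over $t\in[s,s+T]$ of the law of $\eta(t)$.
For $\delta>0$ there is $C_\delta$ such that, for all large $T$ and all measurable sets $E$,
\begin{align*}
\frac1T\,\EE\int_s^{s+T}\One\{X_t\mbox{ is alive and alone at its site},\ \theta_{X_t}\eta(t)\in E\}\,dt
&\le\delta+C_\delta\,\pi(E)^{1/2},\\
\frac1T\,\EE\int_s^{s+T}\One\{X_t\mbox{ is alive and not alone at its site}\}\,dt
&\le\delta+C_\delta\,nT^{-1/2}.
\end{align*}
\end{lem}

\begin{proof}
By Lemma~\ref{mobile}~(b) and (\ref{displ}), at a cost $\delta$ we may restrict both integrals to the times when
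$|\eta_{X_t}(t)|\le M$ and $|X_t-X_s|\le A\sqrt T$, for suitable $M$ and $A$.

Suppose that $X$ shares its site with $m-1\ge1$ others.
By Lemma~\ref{release}, within one unit of time it separates from all of them with probability at least $c_M/m$.
The expected number of pairwise separations is thus at least $c_M/2$.
By (\ref{tanaka}), the expected total number of separations involving $X$ is $O(n\sqrt T)$. This proves the second bound.

Call a ring \emph{active} if it modifies the network with gradient $\eta$.
Let this network be driven by a family of rings $\Pi^1$, and let $\Pi^2$ and $\Pi^3$ be independent copies.
For $i=2,3$ combine the active rings of $\Pi^1$ with those rings of $\Pi^i$ which would not be active.
Activity is predictable, so each combination is again a Poisson family with the original intensity, and produces the same $\eta$.
Using independent labelings, we obtain two copies $X$ and $\tilde X$ of the discrepancy.
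They are walkers for the joint filtration, and are i.i.d.\ given $\Pi^1$.

Let $p_t(y)$ be the conditional probability, given $\Pi^1$, that $X$ is alive and alone at $y$ at time $t$ with $|\eta_y(t)|\le M$.
Then $\EE\sum_yp_t(y)^2$ is the probability that this holds for both copies at a common site.
From such a state, use the rings in the proof of Lemma~\ref{release}, the last one being taken in $\Pi^2$.
They move $X$ and not $\tilde X$, so the copies separate within one unit of time with probability at least $c_M$.
By (\ref{tanaka}),
\[
\EE\int_s^{s+T}\sum_yp_t(y)^2\,dt\le C_M\sqrt T\,.
\]
By the Cauchy-Schwarz inequality and shift invariance, the restricted first integral has mean at most
\[
\EE\int_s^{s+T}\sum_{|y-X_s|\le A\sqrt T}\One_E(\theta_y\eta(t))\,p_t(y)\,dt
\le\bigl(CAT^{3/2}\pi(E)\bigr)^{1/2}\bigl(C_M\sqrt T\bigr)^{1/2},
\]
which proves the first bound.
\end{proof}

\noindent{\em Proof of Theorem~\ref{homog}\/}.
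The first statement is in Lemma~\ref{stat}.
Let $\eta$ be stationary and $X$ be the positive lone discrepancy started at $0$.
The process $\theta_{X_t}\eta(t)$ is Markov. Let $\nu_T$ be the average of its laws over $[0,T]$.
Each $\nu_T$ has a density with respect to $\mu$.
By Lemma~\ref{krylov}, these densities are uniformly integrable along any sequence $T\to\infty$.
A weak limit point in $L^1(\mu)$ gives a probability $\nu\ll\mu$ which is invariant for this process.
By the Birkhoff theorem, $\Gamma_t/t$ converges a.s.\ when $\eta(0)$ has law $\nu$.
Hence it converges with positive probability when $\eta(0)$ has law $\mu$.

Consider the positive lone discrepancies started from two different sites. Once they meet, they stay together.
Their difference is a martingale of constant sign, hence converges.
Their clocks go to infinity by Lemma~\ref{mobile}~(c), so they meet a.s.
Therefore $\liminf\Gamma_t/t$ and $\limsup\Gamma_t/t$ are shift invariant functions of $\eta(0)$ and the rings.
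By ergodicity they are constants, which must be equal.
Their value $2D$ is at most $1$, and is positive by Lemma~\ref{mobile}~(c). Reflection gives the result for the negative sign.

\subsection{The response to a perturbation}

A family of random functions $\psi^\eps$ on $\RR$ is \emph{tame} if $\sup_x|\psi^\eps(x)|/(1+|x|)$ is tight.
It is \emph{regular} if it is also tight in $C(\RR)$.
We write $\psi^\eps\preceq\chi^\eps$ if $(\psi^\eps-\chi^\eps)^+\to0$ in probability, uniformly on compact sets, as $\eps\to0$.
By Lemma~\ref{holder} and a union bound, $z^\eps(t,\cdot)$ is tame, uniformly for bounded $t$.
It is regular after linear interpolation in $x$, which we perform whenever needed.

\begin{lem}\label{response}
Let $0\le t_0<t_1$. Let $h$ be flat, let $h'$ be a free network started at time $L^2t_0$, and let
$v^\eps(t,x)=L^{-1/2}(h'-h)_{\lfloor Lx\rfloor}(L^2t)$.
Assume that $v^\eps(t_0)$ is tame, that $\psi^\eps$ is regular, and that both are $\FF_{L^2t_0}$-measurable.
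If $v^\eps(t_0)\preceq\psi^\eps$, then $v^\eps(t)\preceq P_{t-t_0}\psi^\eps$ on $[t_0,t_1]\times\RR$.
The same holds with $\succeq$.
\end{lem}

\begin{proof}
{\em Step 1\/}.
Let $s=L^2t_0$ and $T=L^2(t_1-t_0)$.
Assume that the initial discrepancies are deterministic, and that there are $n=O(\sqrt L)$ of them.
We show that for bounded Lipschitz $\phi$, uniformly over the discrepancies $X$,
\begin{equation}\label{bg}
\EE\sup_{t\le s+T}\left|\int_s^t\phi(X_r/L)\,(a_r-D)\,\One\{X_r\mbox{ is alive}\}\,dr\right|=o(T)\,.
\end{equation}
Let $e_S(\eta)$ be the larger, over the two signs, of $\EE|S^{-1}\int_0^Sa_r\,dr-D|$
for a lone discrepancy started at $0$ in the gradient $\eta$, with $\beta=1$.
Theorem~\ref{homog} gives $\mu(e_S)\to0$ as $S\to\infty$.

Fix $S$, and cut time into blocks of length $S$ with a uniform random offset.
Freezing $\phi(X_r/L)$ within each block costs $O(T\sqrt S/L)$.
If $X$ is alone at the beginning of a block, it follows a lone discrepancy until it meets another one.
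By (\ref{tanaka}) the expected total number of its meetings is $O(n\sqrt T)=o(T)$.
Replacing $\beta$ by $1$ within a block has an effect $o(1)$.
Thus, up to $o(T)$, the left side of (\ref{bg}) is at most a constant times
\[
\EE\int_s^{s+T}\One\{X_r\mbox{ is alive}\}\bigl(e_S(\theta_{X_r}\eta(r))\One\{X_r\mbox{ is alone}\}+\One\{X_r\mbox{ is not alone}\}\bigr)\,dr\,.
\]
The function $e_S$ is a uniform limit of bounded local functions, so $\pi(e_S)\to\mu(e_S)$ by Lemma~\ref{stat}.
By Lemma~\ref{krylov} with $E=\{e_S>\delta\}$, the last expectation is at most
$T\bigl(3\delta+C_\delta(\mu(e_S)/\delta)^{1/2}+o(1)\bigr)$.
Let $S\to\infty$ and then $\delta\to0$.

{\em Step 2\/}.
Let $\psi$ be piecewise linear with compact support, and $h'_x(s)=h_x(s)+\lfloor\sqrt L\,\psi(x/L)\rfloor$.
We show that $v^\eps(t)-P_{t-t_0}\psi\to0$ uniformly, in probability.
Let $\zeta^\eps_t=L^{-1/2}\sum_x\zeta_x(L^2t)\delta_{x/L}$.
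These signed measures have bounded total mass, and by (\ref{displ}) no mass escapes to infinity.
For $\phi\in C_c^\infty$, the martingale part of $\langle\zeta^\eps_t,\phi\rangle$ has bracket $O(L^{-1/2})$.
By (\ref{bg}) applied to $\phi''$, uniformly in $t$ and in probability,
\[
\langle\zeta^\eps_t,\phi\rangle=\langle\zeta^\eps_{t_0},\phi\rangle+D\int_{t_0}^t\langle\zeta^\eps_r,\phi''\rangle\,dr+o(1)\,.
\]
Uniqueness for the heat equation shows that $\zeta^\eps_t$ converges weakly to $P_{t-t_0}\psi'$, uniformly in $t$.

The same argument applies to the two systems started with only the positive or only the negative discrepancies.
Their limits have bounded densities, so their monotone distribution functions converge uniformly in $(t,x)$.
As the order of gradients is preserved, $\zeta$ lies between these two systems.
Hence the distribution function $v^\eps(t,\cdot)$ of $\zeta^\eps_t$ is asymptotically equicontinuous, uniformly in $t$, and converges uniformly.

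{\em Step 3\/}.
In the general case, fix $\delta>0$.
Choose $R$ such that $|v^\eps(t_0)|$ and $|\psi^\eps|$ are bounded by $R(1+|x|)$ with probability $1-\delta$, and then choose $A$ large.
By tightness there are finitely many functions $\psi_j$ as in Step~2, bounded by $(R+1)(1+|x|)$, with the following property.
For small $\eps$, with probability at least $1-3\delta$, one of them satisfies
$|\psi_j-\psi^\eps|\le\delta$ and $v^\eps(t_0)\le\psi_j+2\delta$ on $[-2A,2A]$.
Compare $h'$ with the network of Step~2 for this $\psi_j$.
By Lemma~\ref{local}, on $[t_0,t_1]\times[-A,A]$ we have
\[
v^\eps(t)\le P_{t-t_0}\psi_j+2\delta+o(1)
\]
up to a term of mean $O(RAe^{-cA})$, with constants depending on $t_1$.
There we also have $|P_{t-t_0}(\psi_j-\psi^\eps)|\le\delta+O(RAe^{-cA})$.
Let $A\to\infty$ and then $\delta\to0$. The lower bound is symmetric.
\end{proof}

\subsection{The free limit: proof of Theorem~\ref{free}}

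By Lemma~\ref{holder}, $z^\eps$ is tight, and $z^\eps(t,x)$ has bounded moments of all orders, uniformly in $x$ and bounded $t$.
Let $z$ be a limit point, $\phi\in C_c^\infty$, and $s<t\le s+1$.

{\em The drift\/}.
Let $\check h$ be a flat network which uses independent rings before time $L^2s$, and the rings of $h$ afterwards.
By Lemma~\ref{response},
\[
z^\eps(t)-\check z^\eps(t)-P_{t-s}\bigl(z^\eps(s)-\check z^\eps(s)\bigr)\to0
\]
in probability on compact sets.
The process $\check z^\eps$ is centered and independent of the $\sigma$-field $\mathcal G_s$ generated by the rings of $h$ before $L^2s$.
By uniform integrability,
\begin{equation}\label{drift}
\EE\bigl(\langle z^\eps(t),\phi\rangle\bigm|\mathcal G_s\bigr)-\langle z^\eps(s),P_{t-s}\phi\rangle\to0\quad\mbox{in }L^2.
\end{equation}
Hence $N_t(\phi)=\langle z(t),\phi\rangle-D\int_0^t\langle z(r),\phi''\rangle\,dr$ is a continuous martingale for the filtration of $z$.

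{\em The bracket\/}.
By (\ref{dynkin}), up to a vanishing discretization error, $\langle z^\eps(t),\phi\rangle=M^\eps_t+A^\eps_t$ with
\[
M^\eps_t=L^{-3/2}\sum_x\phi\Bigl(\frac xL\Bigr)M_x(L^2t)\,,\qquad
A^\eps_t=L^{-3/2}\sum_x\Bigl(\phi\Bigl(\frac xL\Bigr)-\phi\Bigl(\frac{x+1}L\Bigr)\Bigr)Y_x(L^2t)\,.
\]
Since $c_x-1$ is a bounded discrete gradient, the bracket of $M^\eps$ converges to $2t\int\phi^2$.
Thus $M^\eps$ converges to a Brownian motion with this variance.

Let $S=L^2(t-s)$. Consider a customer added or removed after time $L^2s$, at distance $d$ from the support of $\phi(\cdot/L)$.
By Lemma~\ref{dipole}~(a) and (b), its influence on $A^\eps_t-A^\eps_s$ is at most $CL^{-5/2}\min(\sqrt S,S/d)$.
By (\ref{bracket}), the conditional variance of $A^\eps_t-A^\eps_s$ given $\mathcal G_s$ is at most
\[
CSL^{-5}(SL+S^{3/2})\le C(t-s)^2.
\]
By (\ref{drift}), its conditional mean has $L^2$ norm at most $C(t-s)+o(1)$.
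Any limit point of $A^\eps$ is therefore Lipschitz in $L^2$, and has zero quadratic variation.

It follows that $N(\phi)$ has bracket $2t\int\phi^2$ for every $\phi$.
By the L\'evy characterization, $N/\sqrt2$ is a cylindrical Brownian motion.
Thus $z$ is a weak solution with bounded moments, hence is the mild solution.

\section{Reflection and the functional limit theorem}
\label{refl}

\subsection{The transient regime}

Let $\varphi$ be either $0$ or $b+|x|/b$.
Let $u^\eps_\varphi$ be the true network started at time $0$ from $\lfloor\sqrt L\,\varphi(x/L)\rfloor$, scaled as in Theorem~\ref{main}.
Let
\begin{equation}\label{snell}
U_\varphi(t,x)=\sup_{\tau\le t}\EE_B\bigl(z(t,x)-z(t-\tau,x+B_\tau)-\tau+\varphi(x+B_t)\One_{\tau=t}\bigr)\,.
\end{equation}

\begin{lem}\label{transient}
The pair $(u^\eps_0,u^\eps_\varphi)$ converges in law to $(U_0,U_\varphi)$.
\end{lem}

\begin{proof}
Fix a finite horizon. Let $\psi^\eps=t-z^\eps$ and $v^\eps=u^\eps_\varphi+\psi^\eps$.
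Thus $v^\eps$ is the scaled difference between the true network and the flat network, and $v^\eps\ge\psi^\eps$.
Lemma~\ref{cone} with $\kappa=R$ and $b=R^2$ for large $R$ shows that $u^\eps_\varphi$ is tame, and hence so is $v^\eps$.

Fix a small $\delta>0$, and let $t_k=k\delta$, $\lambda=\delta^{1/8}$, and $\varpi(x)=1+|x|$. Define
\[
V_0=\varphi\,,\qquad V_{k+1}=\max\bigl(P_\delta V_k,\psi^\eps(t_{k+1})\bigr)\,,\qquad
V(t)=P_{t-t_k}V_k\quad\mbox{for }t_k\le t<t_{k+1}\,.
\]
Each $V_k$ is regular and $\FF_{L^2t_k}$-measurable.
At each time $L^2t_k$, start a free network from $\lfloor\sqrt L\,\lambda\varpi(x/L)\rfloor$.
Let $\mathcal P$ be the event that each of them stays positive during its time step.
By Lemma~\ref{cone}, $\limsup_{\eps\to0}\PP(\mathcal P^c)\to0$ as $\delta\to0$.
We prove by induction over the time steps that
\begin{equation}\label{sandwich}
V(t)\preceq v^\eps(t)\,,\qquad\mbox{and on $\mathcal P$}\quad v^\eps(t)\preceq V(t)+\lambda P_t\varpi\,.
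\end{equation}

After $t_k$, the true network lies above the free network with the same state at $t_k$.
Lemma~\ref{response} gives $P_{t-t_k}V_k\preceq v^\eps(t)$ on $[t_k,t_{k+1}]$.
Together with $v^\eps\ge\psi^\eps$, this carries the lower bound to $t_{k+1}$.

For the upper bound, start a free network at time $L^2t_k$ from the maximum of $Q$ and $\lfloor\sqrt L\,\lambda\varpi(x/L)\rfloor$.
On $\mathcal P$ it stays positive during the step, and hence stays above $Q$.
Its initial scaled difference with the flat network is, up to rounding,
\[
\max\bigl(v^\eps(t_k),\psi^\eps(t_k)+\lambda\varpi\bigr)\preceq V_k+\lambda P_{t_k}\varpi\,,
\]
since $V_k\ge\psi^\eps(t_k)$ and $P_t\varpi\ge\varpi$.
This holds on the $\FF_{L^2t_k}$-measurable event that positivity held in the earlier steps, and we apply Lemma~\ref{response} on that event.
As $P_\delta V_k\le V_{k+1}$, this proves (\ref{sandwich}).

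By dynamic programming, $V-\psi^\eps$ is given by (\ref{snell}) with $z^\eps$ in place of $z$
and with $\tau$ restricted by $t-\tau\in\delta\NN$.
By Theorem~\ref{free} and tameness, it converges in law to the same functional of $z$, jointly for the two initial states.
Rounding a stopping time up to the grid shows that this functional converges to $U_\varphi$ uniformly on compact sets as $\delta\to0$,
because $z$ is continuous with at most linear growth and $\varphi\ge0$.
Since $\lambda\to0$, the result follows from (\ref{sandwich}).
\end{proof}

\subsection{The inversion of limits: proof of Theorem~\ref{main}}

Let $T$ be large and $\varphi(x)=T^{1/4}+T^{-1/4}|x|$.
By Lemma~\ref{inv} and monotonicity, the network in equilibrium satisfies
\[
u^\eps_0\le u^\eps\le u^\eps_\varphi
\]
at all positive times, outside an event of probability $O(1/T)$ uniformly in $\eps$.
We show that for fixed $A$, the supremum of $U_\varphi-U_0$ over $|t-T|\le A$ and $|x|\le A$ goes to $0$ in probability as $T\to\infty$.

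Let $R_T=\sup_{t\le2T,\,x\in\RR}|z(t,x)|/\varphi(x)$.
It is finite, and by scaling its law does not depend on $T$.
For $(t,x)$ in the window, $\sup_{s\le t}\varphi(x+B_s)$ has $L^2$ norm $O(T^{1/4})$.
Let $\tau$ be optimal within $1/T$ in (\ref{snell}).
As $U_\varphi\ge0$, its payoff is at least $-1$, and hence $\EE_B(\tau)\le C(1+R_T)T^{1/4}$.
Therefore $\PP_B(\tau=t)\le C(1+R_T)T^{-3/4}$.
Using the same $\tau$ for $U_0$ and the Cauchy-Schwarz inequality,
\[
0\le U_\varphi(t,x)-U_0(t,x)\le T^{-1}+\EE_B\bigl(\varphi(x+B_t)\One_{\tau=t}\bigr)\le C(1+R_T)^{1/2}T^{-1/8}.
\]

The process $U_0(T+\cdot,\cdot)$ has the law of $u^T$ in (\ref{loynes}), and $u^\eps$ is stationary.
By Lemma~\ref{transient}, on any compact set the Prokhorov distance between the laws of $u^\eps$ and $u^T$
has an upper limit as $\eps\to0$ which goes to $0$ as $T\to\infty$.
Hence the laws of the continuous fields $u^T$ form a Cauchy family, and $u^\eps$ converges in law to their limit.
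Since $u^T$ increases to $u$, this limit is the law of a finite and continuous version of $u$.

Lemma~\ref{inv} gives the convergence of moments.
The limit law is identified in Theorem~\ref{airy}, proved below.
The Airy equation gives $\int_0^\infty y\,\Ai(y-\omega)^2\,dy=\frac{2\omega}3\int_0^\infty\Ai(y-\omega)^2\,dy$,
and (\ref{mean}) follows since $\eps\sim1-\rho$.

\subsection{The invariant law of the limit: proof of Theorem~\ref{airy}}

Finiteness and continuity have just been proved, and stationarity is clear from the construction.
We use two results on (\ref{spde}) in $(-R,R)$ with zero boundary values, stated after a linear change of variables.
\begin{enumerate}
\item (Nualart and Pardoux~\cite{NP}.) There is a unique continuous solution for each continuous non-negative initial state vanishing at $\pm R$.
It is the sum of the solution without reflection and of the solution of a deterministic parabolic obstacle problem.
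The latter depends continuously on the obstacle for the uniform norm.
\item (Zambotti~\cite{Zambotti}.) Take the law of the Brownian excursion $e$ on $[-R,R]$ with variance $1/D$ per unit length,
weight it by $\exp(-\int e(x)\,dx)$, and normalize. This law is invariant.
\end{enumerate}

For a smooth obstacle, the solution of the obstacle problem is the value of the associated optimal stopping problem~\cite{BL}.
By continuity of both sides, this extends to continuous obstacles.
The stochastic convolutions on $\RR$ and on $(-R,R)$ differ by a solution of the heat equation in the strip, which does not affect the payoffs.
Hence the solution $u^{T,R}$ started from $0$ at time $-T$ is given by (\ref{loynes}),
with $\tau$ also bounded by the exit time of $x+B$ from $(-R,R)$.
It increases with $T$ and $R$, and by dominated convergence $u^{T,R}\uparrow u^T$ as $R\to\infty$.
Thus $u=\sup_{T,R}u^{T,R}$.

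A non-zero initial state adds a reward only on the event that $x+B$ has not left $(-R,R)$, and the probability of this event vanishes as $T\to\infty$.
Hence $\lim_Tu^{T,R}(0,\cdot)$ has the invariant law above.

By the Feynman-Kac formula, the finite-dimensional marginals of this law are expressed by the semigroup $e^{-sH}$ of
\[
H=-\frac1{2D}\frac{d^2}{dy^2}+y\quad\mbox{on }(0,\infty)\mbox{ with Dirichlet condition at }0\,.
\]
The two ends of the excursion contribute factors $e^{-sH}\chi$, where $\chi$ is a fixed positive square integrable function and $s\to\infty$ with $R$.
The operator $H$ has discrete spectrum and the simple positive ground state $\Phi$.
After normalization, these factors therefore converge in $L^2$ to a multiple of $\Phi$.
The marginals converge to those of the stationary ground state transform of $H$, which is the diffusion in the statement (see also~\cite{FS,ISV}).
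Its invariant density is proportional to $\Phi^2$, and the proof is complete.

\end{document}
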